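\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Am}{\mathbb{A}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\rmO}{\mathrm{O}}
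\newcommand{\rmo}{\mathrm{o}}
\newcommand{\rad}{r_{\mathrm{ad}}}
\newcommand{\xr}{\xi_{\mathrm{r}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\begin{center}
{\Large\bfseries Marginally stable pulled fronts are selected in every dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
The marginal stability conjecture states that a front invading an unstable state attracts localized initial data when its linearization is marginally stable. For pulled fronts in systems without a comparison principle, it has been proved on the real line, for rigid fronts that leave behind a stable constant state. We prove it for isotropic parabolic systems in every space dimension $d$, for rigid and for time-periodic fronts. If the wake is a stable constant state, the stability assumptions are purely spectral. In dissipative systems the wake may also be patterned or unstable, provided that no secondary invasion keeps pace with the front, and this condition cannot be dropped. The basin of the front is open and contains compactly supported data. Solutions converge to the front at the radius $ct-\frac{d+2}{2\eta}\log t$, up to a shift and a phase that depend on the direction. In the plane, the basin of an oscillatory front has infinitely many components, which correspond to rings and spirals.
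\end{abstract}

\section{Introduction}

A localized disturbance of an unstable state spreads by forming a front. Fronts typically exist for a whole interval of speeds, and the marginal stability conjecture \cite{DL,vS} predicts which of them are observed: those whose linearization is marginally stable in an exponentially weighted space. For pulled fronts, which travel at the linear spreading speed, one might think that the leading edge decides everything. Avery, Holzer and Scheel \cite{AHS} showed that it does not. One leading edge can be followed by many different selected fronts, for instance when a secondary invasion catches up with the primary one. This raises the question of what one has to know, in addition to the leading edge, to conclude that a given front is selected. The natural setting for this question is a compactly supported disturbance in the plane or in space.

Our main result, Theorem~\ref{t:main}, gives an answer in every dimension. It is enough to know that the linearization at the planar front has no growing or neutral modes, and that nothing in the wake travels as fast as the front. The second condition is not needed when the wake is a stable constant state.

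\paragraph{Earlier work.}
For the Fisher--KPP equation, the logarithmic delay is due to Bramson \cite{Br} on the line and to G\"artner \cite{Gae} in $\R^d$. Convergence to the front in $\R^d$ was proved by Ducrot \cite{Du} and, with a convergent shift, by Roquejoffre, Rossi and Roussier-Michon \cite{RRR}. These results rest on positivity. Matched asymptotics predict a logarithmic delay in general systems, together with a logarithmic phase drift for oscillatory fronts \cite{EvS,ESvS}.

The results closest to ours are those of Avery and Scheel \cite{AS} and Avery \cite{Av}, on which \cite{AHS} relies. They concern rigid fronts on the line with an exponentially stable constant wake, and show that open sets of steep data stay $\eps$-close to the front. For rigid pattern-forming fronts on the line, nonlinear stability is known in the pulled case \cite{ACRS} and selection in the pushed case \cite{ACR}. Fronts with unstable wakes have been shown to be convectively stable in specific models \cite{BGS,Ga}, against perturbations that do not change the tail. The selection of oscillatory fronts, and selection for systems in two dimensions, are described as open in \cite[\S6]{AHS2} and \cite[\S1.2]{HJ}.

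\paragraph{The leading edge and the front.}
We study
\begin{equation}\label{e:pde}
u_t=P(\Delta)u+\cN(u),\qquad x\in\R^d,\quad u\in\R^N,
\end{equation}
where $P(s)=\sum_{j=0}^mP_js^j$, $m\geq1$, has real matrix coefficients, the eigenvalues of $(-1)^mP_m$ have negative real parts, and $\cN\in C^2$ satisfies $\cN(0)=0$, $\cN'(0)=0$. Reaction-diffusion systems are the case $m=1$. In the coordinates $z=(\xi,y)=(x_1-ct,x_2,\dots,x_d)$, the equation reads
\begin{equation}\label{e:co}
U_t=\cL_0U+\cN(U),\qquad \cL_0=P(\Delta)+c\partial_\xi .
\end{equation}
A solution is \emph{ancient} if it is defined for all $t\leq0$ and $z\in\R^d$. The first two hypotheses are one-dimensional.

\begin{hypothesis}[Linear spreading speed]\label{h:1}
There are $c,\eta>0$ and $k_*,\omega_*\in\R$, with $k_*=0$ if $\omega_*=0$, such that $M(\nu)=P(\nu^2)+c\nu$ and $\nu_*=-\eta+\rmi k_*$ have the following properties.
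\begin{itemize}
\item If $k\in\R$ and $\lambda$ is an eigenvalue of $M(-\eta+\rmi k)$ with $\Re\lambda\geq0$, then $(k,\lambda)=\pm(k_*,\rmi\omega_*)$.
\item $\rmi\omega_*$ is an algebraically simple eigenvalue of $M(\nu_*)$. Its continuation is $\rmi\omega_*+D(\nu-\nu_*)^2+\rmO(|\nu-\nu_*|^3)$, with $\Re D>0$.
\end{itemize}
\end{hypothesis}

We call the case $\omega_*=0$ \emph{rigid}, and then set $p=1$ and $\Am=(0,\infty)$. We call the case $\omega_*\neq0$ \emph{oscillatory}, and then set $p=2\pi/|\omega_*|$ and $\Am=\C\setminus\{0\}$.

\begin{hypothesis}[Existence of a pulled front]\label{h:2}
Equation \eqref{e:co} has a bounded solution $q(t,\xi)$, $p$-periodic in $t$, such that
\[
\rme^{\eta\xi}q(t,\xi)=\xi\Re\big(\rme^{\rmi(k_*\xi+\omega_*t)}r\big)+\rmO(1),\qquad \xi\geq0,
\]
where $r\neq0$ and $M(\nu_*)r=\rmi\omega_*r$. In the rigid case, $q$ is independent of $t$ and $r$ is real.
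\end{hypothesis}

We label the translates of $q$ by their amplitude $a=\rme^{\rmi\omega_*t_0-\nu_*\xi_0}\in\Am$, writing $q_a(t,\xi)=q(t+t_0,\xi-\xi_0)$. Thus $q_a$ has the asymptotics of Hypothesis~\ref{h:2} with $r$ replaced by $ar$, and $q_a(t,\xi)=q_{a\exp(\rmi\omega_*t)}(0,\xi)$.

\paragraph{Marginal stability and the wake.}
A \emph{wake} of $q$ is a locally uniform limit of $q(t,\xi+\xi_j)$ with $\xi_j\to-\infty$. Let $w$ be either $q$ or a wake. A \emph{mode} of $w$ is a nonzero solution of
\begin{equation}\label{e:lin}
W_t=\cL_0W+\cN'(w)W
\end{equation}
of the form $W=\rme^{\lambda t+\rmi\ell\cdot y}\varphi(t,\xi)$, where $\ell\in\R^{d-1}$ and $\varphi$ is $p$-periodic in $t$. In the rigid case we take $\varphi$ independent of $t$. We fix a rate $\kappa\geq0$ for the wake and use the weights
\[
\rho_b(\xi)=\rme^{\kappa\xi}\quad\text{for }\xi\leq0,\qquad \rho_b(\xi)=\rme^{b\xi}\quad\text{for }\xi\geq0 .
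\]

\begin{hypothesis}[Marginal stability]\label{h:3}
The front has no mode with $\Re\lambda\geq0$ and $\rho_\eta\varphi$ bounded. No wake has a mode with $\Re\lambda\geq0$ and $\rme^{\kappa\xi}\varphi$ bounded.
\end{hypothesis}

The translation modes do not violate this hypothesis, since they grow linearly in the weight $\rho_\eta$. For $\kappa>0$, the condition on the wake says that perturbations fall behind the front. They are allowed to grow while doing so.

\begin{hypothesis}[The front outruns its wake]\label{h:4}
One of the following holds.
\begin{itemize}
\item[(a)] $\kappa=0$, and $q(t,\xi)$ converges to a constant $u_-$ as $\xi\to-\infty$. In this case we set $\cU=\R^N$.
\item[(b)] $\kappa>0$, and there are an open set $\cU\subset\R^N$, containing the closure of $\{sq(t,\xi):s\in[0,1],\ t,\xi\in\R\}$, and a compact set $\cK$, such that solutions with initial values in $\cU$ stay in $\cK$. Moreover, if $U$ is an ancient solution of \eqref{e:co} with values in $\cK$, $w$ is a wake, and $\rme^{\kappa\xi}(U-w)$ is bounded, then $U=w$.
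\end{itemize}
\end{hypothesis}

The typical solution excluded by (b) is a secondary front that invades $w$ with speed at least $c$. For rigid fronts and $d=1$, the assumptions of \cite{Av} imply Hypotheses~\ref{h:1}--\ref{h:3} and \ref{h:4}(a).

\paragraph{Main result: selection in $\R^d$.}
Set $\beta=\frac34\eta$ and
\[
X(t)=ct-\frac{d+2}{2\eta}\log t,\qquad \vartheta(t)=\omega_*t-k_*\frac{d+2}{2\eta}\log t .
\]
For a continuous function $a:\Sp\to\Am$, we measure the distance of a solution from the front by
\[
\dist_a(u,t)=\sup_{x\neq0}\ \rho_\beta(\xi)\,\big|u(t,x)-q_{a(\theta)\exp(\rmi\vartheta(t))}(0,\xi)\big|,\qquad \theta=\frac{x}{|x|},\quad \xi=|x|-X(t).
\]
Fix $\eta_1>\eta$. Let $Y$ be the space of continuous functions with $\rme^{\eta_1|x|}u(x)\to0$ at infinity, with the norm $\sup\rme^{\eta_1|x|}|u(x)|$.

\begin{definition}[Basin]\label{d:basin}
The basin $\cB$ of $q$ is the set of $u_0\in Y$ with values in $\cU$ whose solution is global and satisfies $\dist_a(u,t)\to0$ as $t\to\infty$, for some continuous $a:\Sp\to\Am$. We write $a=a[u_0]$ for this asymptotic amplitude.
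\end{definition}

For such a solution, the front in the direction $\theta$ is located at $|x|=X(t)+\eta^{-1}\log|a(\theta)|+\rmo(1)$. The convergence is uniform in $\R^d$ if $\kappa=0$. If $\kappa>0$, it is uniform in $\{|x|\geq X(t)-L\}$ for every $L$.

\begin{theorem}[Marginal stability $\Longrightarrow$ selection in $\R^d$]\label{t:main}
Let $d\geq1$ and assume Hypotheses~\ref{h:1}--\ref{h:4}.
\begin{itemize}
\item[(i)] The basin $\cB$ contains compactly supported functions. More precisely, for every continuous $a_0:\Sp\to\Am$ and every $\eps>0$ there are a compactly supported $u_0\in\cB$ and a constant $\alpha\in\Am$ with $\sup|\alpha^{-1}a[u_0]-a_0|<\eps$.
\item[(ii)] The basin is open in $Y$, and $u_0\mapsto a[u_0]$ is continuous from $\cB$ to $C(\Sp,\Am)$.
\end{itemize}
In particular, if $d=2$ and the front is oscillatory, then the winding number of $a[u_0]$ is locally constant on $\cB$ and takes every integer value, so that $\cB$ has infinitely many components.
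\end{theorem}

We illustrate the hypotheses with a stable, an unstable and a patterned wake.

\paragraph{Example 1: Equal diffusivities and multiple fronts.}

\begin{proposition}\label{p:equal}
For systems $u_t=\Delta u+f(u)$, Hypotheses~\ref{h:1}--\ref{h:3} and \ref{h:4}(a) hold for all $d$ if they hold for $d=1$. For scalar $f\in C^2$ with $f(0)=0$ and $f'(0)=\eta^2>0$, they hold for every front of speed $2\eta$ with $q'<0$, $f'(u_-)<0$, and the asymptotics of Hypothesis~\ref{h:2}.
\end{proposition}

Hence the arbitrarily many coexisting fronts of \cite[Proposition~1.6]{AHS} all have open basins containing compactly supported data, in every dimension.

\paragraph{Example 2: Staged invasion with an unstable wake.}
Consider
\begin{equation}\label{e:staged}
\begin{aligned}
\partial_tu_1&=\Delta u_1+u_1-u_1^3,\\
\partial_tu_2&=\Delta u_2+(2u_1^2-1+\mu+\gamma u_2^2)(u_2-u_2^3).
\end{aligned}
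\end{equation}
For $\gamma=0$ this is the skew-coupled system of \cite{AHS}. Let $q=(q_1,0)$, where $q_1$ is the positive front of speed $2$. Its wake $(1,0)$ is unstable for $\mu>-1$. For $\mu\gtrsim0$, the instability catches up and produces the four fronts found in \cite{AHS}. For $\mu<0$, the outcome depends on the nonlinear term.

\begin{proposition}\label{p:staged}
Let $-1<\mu<0$, $\kappa=1$, $\cU=(-2,2)\times(-1,1)$ and $\cK=\overline{\cU}$. For all $\gamma\geq0$, Hypotheses~\ref{h:1}--\ref{h:3} hold and solutions starting in $\cU$ stay in $\cK$. If $\gamma=0$, Hypothesis~\ref{h:4}(b) holds. If $\gamma$ is large, the basin of $q$ is not open.
\end{proposition}

The exclusion of secondary invasions therefore cannot be removed from Theorem~\ref{t:main}.

\paragraph{Example 3: Rings and spirals in the Swift--Hohenberg equation.}
For
\begin{equation}\label{e:sh}
u_t=-(1+\Delta)^2u+\mu u-u^3,\qquad\mu>0,
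\end{equation}
planar fronts were constructed for small $\mu$ in \cite{CE1,EW}, and the stability of fronts faster than the linear spreading speed was studied in \cite{ES}. Define $\eta,k_*>0$ and $c,\omega_*$ by
\begin{equation}\label{e:shc}
\mu=4\eta^2+24\eta^4,\qquad k_*^2=1+3\eta^2,\qquad c=8\eta(1+4\eta^2),\qquad\omega_*=8\eta k_*^3 .
\end{equation}

\begin{proposition}\label{p:sh}
For $\mu>0$ and $d\leq3$, equation \eqref{e:sh} satisfies Hypotheses~\ref{h:1}--\ref{h:4}. Every wake is a stationary periodic pattern of \eqref{e:sh} with minimal period $2\pi c/\omega_*$.
\end{proposition}

Solutions in the basin thus lay down stripes parallel to the front, as conjectured in \cite{HS}, with the wavenumber $\omega_*/c$ of Dee and Langer \cite{DL}. If $d=2$ and $a[u_0]$ has winding number $j$, the stripes are displaced by $j$ wavelengths after one turn around the origin. Behind the front they form rings if $j=0$, and a spiral with $|j|$ arms otherwise.

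\paragraph{Idea of the proof.}
The proofs in \cite{AS,Av} construct an accurate approximate solution and control it with sharp semigroup estimates. We instead separate the leading edge from the interface. A method of images for systems (\S\ref{s:images}) shows that any solution whose nonlinear region stays behind $X(t)$ carries a Gaussian tail with an almost conserved amplitude (\S\ref{s:tail}). A Liouville theorem (\S\ref{s:liou}) shows that an ancient solution near the front is determined by this amplitude. A compactness argument combines the two (\S\ref{s:sel}).

The description of the leading edge by a Dirichlet problem goes back to \cite{Br,Gae,EvS,HNRR}. In order-preserving equations, Liouville theorems are an established route to convergence \cite{BH,HNRR,Du}. Here both ingredients are derived without a maximum principle.

\section{Proof of Theorem \ref{t:main}, part I --- a method of images}\label{s:images}

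We write $\langle z\rangle=(1+|z|^2)^{1/2}$, and $\|\cdot\|$ is the supremum norm. Solutions are continuous, grow at most exponentially in space, locally uniformly in time, and satisfy the variation-of-constants formula. Let $K(\tau,z)$ be the kernel of $\rme^{\tau\cA}$, where $\cA=\rme^{\eta\xi}\cL_0\rme^{-\eta\xi}$. On bounded time intervals we have, for every $R$ and every multi-index $\alpha$,
\begin{equation}\label{e:short}
|\partial_z^\alpha K(\tau,z)|\leq C\tau^{-\frac{d+|\alpha|}{2m}}\exp\big(-R|z|\tau^{-\frac1{2m}}\big);
\end{equation}
see \cite[Chapter~9]{Fr}. We use the following standard consequences. If $W_t=\cL_0W+BW$ with $B$ bounded, and $\log\rho$ is Lipschitz, then
\begin{equation}\label{e:gron}
\|\rho W(t+\tau)\|\leq C\rme^{C\tau}\|\rho W(t)\|,\qquad \|\rho\,\partial_z^\alpha W(t+1)\|\leq C\|\rho W(t)\|\quad\text{for }|\alpha|<2m .
\end{equation}
A sequence of solutions that is bounded in such a norm is locally equicontinuous away from the initial time, and one can pass to the limit in the equation.

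\paragraph{The kernel for large times.}
Let $\rad$ be the left eigenvector of $M(\nu_*)$ for $\rmi\omega_*$ with $\rad r=1$. Let $\iota=1$ in the rigid case and $\iota=2$ in the oscillatory case. Put $D_\perp=-c/(2\nu_*)$, so that $\Re D_\perp>0$, and
\[
H(\tau,z)=(4\pi D\tau)^{-\frac12}(4\pi D_\perp\tau)^{-\frac{d-1}2}\exp\Big(-\frac{\xi^2}{4D\tau}-\frac{|y|^2}{4D_\perp\tau}\Big).
\]

\begin{lemma}\label{l:gauss}
For every $R$ there is $C$ such that, for $\tau\geq1$,
\[
\big|K(\tau,z)-\iota\Re\big(\rme^{\rmi(k_*\xi+\omega_*\tau)}H(\tau,z)\,r\rad\big)\big|\leq C\langle\xi\rangle\,\tau^{-\frac{d+2}2}\rme^{-R|z|/\sqrt\tau}.
\]
\end{lemma}

\begin{proof}
The symbol of $\cA$ is $A(k)=P\big((\rmi k_1-\eta)^2-k'\cdot k'\big)+c(\rmi k_1-\eta)$, where $k=(k_1,k')$. We first show that $A(k)$ is stable for real $k$ with $k'\neq0$; compare \cite{HS}. Let $\mathfrak s(\nu)$ be the largest real part of an eigenvalue of $P(\nu^2)$. It is the logarithm of the spectral radius of $\rme^{P(\nu^2)}$, and hence subharmonic \cite{Ve}. It is even, tends to $-\infty$ at the ends of the strip $|\Re\nu|\leq\eta$, and is at most $c\eta$ on the boundary of the strip by Hypothesis~\ref{h:1}. Therefore $\mathfrak s<c\eta$ in the interior. If $\nu^2=(\rmi k_1-\eta)^2-|k'|^2$ and $k'\neq0$, then $2(\Re\nu)^2=|\nu^2|+\Re\nu^2<2\eta^2$ by the triangle inequality. This proves the claim.

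Let $\lambda_P(s)$ be the simple eigenvalue of $P(s)$ near $s=\nu_*^2$ that corresponds to $\rmi\omega_*$. Hypothesis~\ref{h:1} gives $2\nu_*\lambda_P'(\nu_*^2)+c=0$, that is, $\lambda_P'(\nu_*^2)=D_\perp$. The critical eigenvalue of $A(k_*e_1+\zeta)$ is thus $\rmi\omega_*-D\zeta_1^2-D_\perp\zeta'\cdot\zeta'+\rmO(|\zeta|^3)$.

By \eqref{e:short} we may assume that $\tau$ is large. In the Fourier integral for $K$, shift the contour to $\Im k=Rz/(|z|\sqrt\tau)$. This produces the factor $\rme^{-R|z|/\sqrt\tau}$. Outside small neighborhoods of $\pm k_*e_1$, and on the noncritical spectral subspaces inside them, $|\rme^{\tau A(k)}|\leq C\rme^{-\eps\tau\langle k\rangle^2}$ for some $\eps>0$. With $k=k_*e_1+\zeta/\sqrt\tau$, the part of $\rme^{\tau A(k)}$ belonging to the eigenvalue near $\rmi\omega_*$ is
\[
\rme^{\rmi\omega_*\tau}\rme^{-D\zeta_1^2-D_\perp\zeta'\cdot\zeta'}\big(r\rad+\tau^{-1/2}Q(\zeta)\big)+\rmO\big(\tau^{-1}\rme^{-\eps|\zeta|^2}\big),
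\]
where the matrix polynomial $Q$ has only terms of degree one and three. Since $A$ is even in $k'$, $Q$ is odd in $\zeta_1$. Up to a phase, its contribution to $K$ is therefore $\tau^{-1/2}H(\tau,z)$ times a polynomial in $z/\sqrt\tau$ that is divisible by $\xi/\sqrt\tau$. This term and the remainder obey the stated bound. In the oscillatory case, the eigenvalue near $-\rmi\omega_*$ contributes the complex conjugate.
\end{proof}

\paragraph{Mirror points.}
The operator $\cA$ has no reflection symmetry, but the leading term in Lemma~\ref{l:gauss} almost has one, provided that we reflect onto a point with the same phase. For $\xi\geq0$, let $\xi^*$ be the largest number with $\xi^*\leq-\xi$ and $\rme^{\rmi k_*\xi^*}=\rme^{\rmi k_*\xi}$. Then $\xi^*+\xi$ is bounded. For $z'=(\xi',y')$, set
\begin{align*}
K^\sharp(\tau,\xi,z')&=K(\tau,\xi e_1-z')-K(\tau,\xi^*e_1-z'),\\
H^\sharp(\tau,\xi,z')&=H(\tau,\xi e_1-z')-H(\tau,-\xi e_1-z').
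\end{align*}
If $V_t=\cA V+g$ on $[s,t]$, then for $\xi\geq0$
\begin{equation}\label{e:refl}
V(t,\xi e_1)=V(t,\xi^*e_1)+\int K^\sharp(t-s,\xi,z')V(s,z')\rmd z'+\int_s^t\!\!\int K^\sharp(t-\sigma,\xi,z')g(\sigma,z')\rmd z'\rmd\sigma .
\end{equation}

\begin{lemma}\label{l:image}
For $\tau\geq1$ and $\xi\geq0$ we have $K^\sharp=\iota\Re\big(\rme^{\rmi(k_*(\xi-\xi')+\omega_*\tau)}H^\sharp\,r\rad\big)+E$, and
\begin{align}
|K^\sharp|+|H^\sharp|&\leq C\min\big\{1,\ \langle\xi\rangle\langle\xi'\rangle/\tau\big\}\,\mathsf g,\label{e:k1}\\
|E|+|\partial_{\xi'}H^\sharp|&\leq C\min\big\{\tau^{-1/2},\ (\langle\xi\rangle+|\xi'|)/\tau\big\}\,\mathsf g,\label{e:k2}
\end{align}
where $\mathsf g=\tau^{-d/2}\exp\big(-4(|\xi-|\xi'||+|y'|)/\sqrt\tau\big)$. Moreover, for $\Lambda\geq1$ and $\xi\geq0$,
\begin{equation}\label{e:k3}
\int_0^\infty\!\!\int\sup_{|\xi'|\leq\Lambda}|K^\sharp(\tau,\xi,z')|\rmd y'\rmd\tau\leq C\Lambda .
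\end{equation}
\end{lemma}

\begin{proof}
The derivative $\partial_\xi H$ obeys the same bound as the remainder in Lemma~\ref{l:gauss}. So does the error made by replacing $\xi^*$ with $-\xi$ in the argument of $H$. The numbers $|\xi-\xi'|$ and $|\xi^*-\xi'|$ lie between $|\xi-|\xi'||-C$ and $\xi+|\xi'|+C$. This gives \eqref{e:k2}. For \eqref{e:k1}, use in addition that $|1-\rme^{-\zeta}|\leq\min\{2,|\zeta|\}$ for $\zeta=\xi|\xi'|/(D\tau)$.

The inner integral in \eqref{e:k3} is $\rmO(\tau^{-1/2})$ for $\tau\leq\Lambda^2$, by \eqref{e:short} and \eqref{e:k1}. For $\tau\geq\Lambda^2$ it is $\rmO(\Lambda\langle\xi\rangle\tau^{-3/2}\rme^{-4\xi/\sqrt\tau})$. We conclude with the elementary bound
\begin{equation}\label{e:elem}
\int_1^t\langle\xi\rangle\tau^{-3/2}\rme^{-4\xi/\sqrt\tau}\rmd\tau\leq C\rme^{-4\xi/\sqrt t},\qquad 1\leq t\leq\infty,
\end{equation}
which follows from the substitution $\tau\mapsto\xi/\sqrt\tau$.
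\end{proof}

The next lemma takes the place of the maximum principle on a half-space.

\begin{lemma}\label{l:max}
Let $V$ be an ancient solution of $V_t=\cA V+g$. Suppose that $\langle\xi\rangle^{-1/2}V$ and $\rme^{b|\xi|}g$ are bounded for some $b>0$. Then \eqref{e:refl} holds with $s=-\infty$ and without the middle term, and
\[
\|V\|\leq\sup_{\xi\leq0}|V|+C_b\|\rme^{b|\xi|}g\| .
\]
\end{lemma}

\begin{proof}
For fixed $\xi$, the middle term in \eqref{e:refl} is $\rmO((t-s)^{-1/4})$ by \eqref{e:k1}. In the last term, apply \eqref{e:k3} on the layers $\Lambda-1\leq|\xi'|\leq\Lambda$ and sum over $\Lambda=1,2,\dots$. Other values of $y$ follow by translation.
\end{proof}

\section{Proof of Theorem \ref{t:main}, part II --- a Liouville theorem}\label{s:liou}

In this section, norms are taken over $t\leq0$ and $z\in\R^d$. In case (b) of Hypothesis~\ref{h:4}, all solutions of the nonlinear equation in \S\S\ref{s:liou}--\ref{s:sel} are understood to take values in $\cK$.

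\begin{proposition}\label{p:liou}
For every compact $\Am_0\subset\Am$ there is $\delta\in(0,1]$ with the following property. If $a\in\Am_0$ and $U$ is an ancient solution of \eqref{e:co} with
\[
\|\rho_\beta(U-q_a)\|\leq\delta\qquad\text{and}\qquad\|\rho_\eta(U-q_a)\|<\infty,
\]
then $U=q_a$. In case (a), moreover, $u_-$ is the only ancient solution with $\|U-u_-\|\leq\delta$.
\end{proposition}

No smallness is required in the critical weight $\rho_\eta$. Finiteness says only that $U$ and $q_a$ have the same amplitude, and this is why crude estimates in the leading edge will suffice.

\begin{proof}
\emph{Step 1: The interface controls the tail.} Let $W$ be an ancient solution of $W_t=\cL_0W+BW$, with $|B|\leq C_0\min\{1,\rme^{-\beta\xi}\}$ and $\|\rho_\eta W\|<\infty$. We claim that
\begin{equation}\label{e:tail}
\|\rho_\eta W\|\leq C\|\rho_\beta W\|,
\end{equation}
where $C$ depends on $B$ only through $C_0$. Let $\chi(\xi)$ be smooth, with $\chi=0$ for $\xi\leq-1$ and $\chi=1$ for $\xi\geq0$. Then $V=\chi\rme^{\eta\xi}W$ is bounded and solves $V_t=\cA V+g$ with
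\[
g=\chi\rme^{\eta\xi}BW+[\chi,\cA]\rme^{\eta\xi}W .
\]
The commutator has order less than $2m$ and is supported in $-1\leq\xi\leq0$. By \eqref{e:gron} and $2\beta-\eta=\eta/2$, we have $|g|\leq C\|\rho_\beta W\|\rme^{-\eta|\xi|/2}$. Lemma~\ref{l:max} gives \eqref{e:tail}.

\emph{Step 2: The linearized equations have no bounded ancient solutions.} Let either $w=q$ and $\rho=\rho_\eta$, or let $w$ be a wake and $\rho=\rme^{\kappa\xi}$. Let $\mathcal E$ be the Banach space of complex ancient solutions of \eqref{e:lin} with finite norm $\|\rho W\|$. We claim that $\mathcal E=\{0\}$.

The shift $(SW)(t)=W(t-p)$ has norm at most one on $\mathcal E$. The derivatives $\partial_{y_i}$ are also bounded operators on $\mathcal E$, by \eqref{e:gron} and because $w$ does not depend on $y$. Finitely many commuting bounded operators on a nonzero complex Banach space have a joint approximate eigenvalue \cite{SZ}. If $\mathcal E\neq\{0\}$, we thus find $W_j\in\mathcal E$ of norm one and numbers $\sigma,\zeta_i\in\C$, $|\sigma|\leq1$, with
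\begin{equation}\label{e:approx}
(S-\sigma)W_j\to0,\qquad(\partial_{y_i}-\zeta_i)W_j\to0\qquad\text{in }\mathcal E .
\end{equation}

Choose points $(t_j,\xi_j,y_j)$ at which $\rho|W_j|$ is bounded away from zero. If $w=q$, then by \eqref{e:tail} we can even keep $\rho_\beta|W_j|$ away from zero. Since $\rho_\eta|W_j|\leq1$, the $\xi_j$ are then bounded above. Applying a power of $S$ and a translation in $y$, we arrange that $t_j\in(-p,0]$ and $y_j=0$. This preserves \eqref{e:approx} and the bound $\|\rho W_j\|\leq1$.

We now pass to a subsequence. If $w=q$ and $\xi_j$ is bounded, $W_j$ converges locally uniformly to a nonzero element $W$ of $\mathcal E$. In the remaining cases, $w(t,\xi+\xi_j)$ converges to a wake, because the set of wakes is closed under translations in $\xi$ and locally uniform limits. Then $\rme^{\kappa\xi_j}W_j(t,\xi+\xi_j,y)$ converges to a nonzero solution $W$ of the linearization at this wake, with $|W|\leq\rme^{-\kappa\xi}$.

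In all cases $SW=\sigma W$ and $\partial_{y_i}W=\zeta_iW$. Since $W$ is bounded in $y$, the $\zeta_i=\rmi\ell_i$ are imaginary. Forward uniqueness gives $\sigma\neq0$, so $\sigma=\rme^{-\lambda p}$ with $\Re\lambda\geq0$. Hence $W=\rme^{\lambda t+\rmi\ell\cdot y}\varphi(t,\xi)$ with $\varphi$ periodic in $t$ and bounded in the relevant weight. In the rigid case we pass to a nonzero Fourier coefficient of $\varphi$, which changes only $\Im\lambda$. We have found a mode that Hypothesis~\ref{h:3} excludes.

\emph{Step 3: The nonlinear equation.} By translation and forward uniqueness, it suffices to treat $a=1$. Suppose that there are ancient solutions $U_j=q+W_j$ with
\[
0<\eps_j=\|\rho_\beta W_j\|\to0,\qquad\|\rho_\eta W_j\|<\infty .
\]
The $U_j$ are uniformly bounded in both cases of Hypothesis~\ref{h:4}. Step~1 therefore applies with $B_j=\int_0^1\cN'(q+sW_j)\rmd s$ and gives $\|\rho_\eta W_j\|\leq C\eps_j$. Choose $(t_j,\xi_j,y_j)$ with $\rho_\beta|W_j|\geq\eps_j/2$. As before, $\xi_j$ is bounded above, and we may assume that $t_j\in(-p,0]$ and $y_j=0$.

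If $\xi_j$ is bounded, a subsequence of $W_j/\eps_j$ converges to a nonzero ancient solution of the linearization at $q$, bounded in the weight $\rho_\eta$. This contradicts Step~2.

Otherwise, along a subsequence, $\xi_j\to-\infty$ and $q(t,\xi+\xi_j)$ converges to a wake $w$. The functions $\widetilde W_j=W_j(t,\xi+\xi_j,y)$ and the numbers $\tilde\eps_j=\eps_j\rme^{-\kappa\xi_j}$ satisfy
\[
|\widetilde W_j|\leq\tilde\eps_j\rme^{-\kappa\xi}\quad\text{for }\xi\leq|\xi_j|,\qquad|\widetilde W_j(t_j,0)|\geq\tilde\eps_j/2,
\]
and $|\widetilde W_j|\leq\tilde\eps_j\rme^{(\kappa+\beta)|\xi|}$ everywhere. In particular $\tilde\eps_j$ is bounded, and we may assume that it converges. If the limit is zero, a subsequence of $\widetilde W_j/\tilde\eps_j$ converges to a nonzero solution of the linearization at $w$, bounded by $\rme^{-\kappa\xi}$. This contradicts Step~2. If the limit is positive, then $\kappa>0$, and a subsequence of $U_j(t,\xi+\xi_j,y)$ converges to an ancient solution $U\neq w$ with $\rme^{\kappa\xi}(U-w)$ bounded. This contradicts Hypothesis~\ref{h:4}(b).

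For the last statement, suppose that $0<\|U_j-u_-\|\to0$. Translate a point where half of this norm is attained to the origin, divide by the norm, and pass to the limit. The result contradicts Step~2 for the wake $u_-$.
\end{proof}

\section{Proof of Theorem \ref{t:main}, part III --- the Gaussian tail}\label{s:tail}

This section uses only Hypothesis~\ref{h:1}. We consider a solution $u(t)\in Y$ of \eqref{e:pde} that satisfies
\begin{equation}\label{e:env}
|u(t,x)|\leq C_0\min\big\{1,\rme^{-\beta(|x|-X(t))}\big\}\qquad\text{for }s\leq t\leq t_* .
\end{equation}
Constants may depend on $C_0$, but not on $u$, $s$ or $t_*$, and $s$ is large depending on $C_0$. We compare
\[
v(t,\xi,\theta)=\rme^{\eta\xi}u\big(t,(X(t)+\xi)\theta\big)\qquad\text{with}\qquad\cG_a(t,\xi)=\xi\Re\big(a\,\rme^{\rmi(k_*\xi+\vartheta(t))}\rme^{-\xi^2/(4Dt)}r\big).
\]
Here $a\in\C$, and $a\in\R$ in the rigid case. The Gaussian tail determines its amplitude: for large $t$,
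\begin{equation}\label{e:nondeg}
|a|\leq C\sup\big\{|\cG_a(t,\xi)|/\xi:\ \sqrt t\leq\xi\leq2\sqrt t\big\}.
\end{equation}
Indeed, in the rigid case all quantities are real. If $k_*\neq0$, the phase takes all values on this interval. If $k_*=0\neq\omega_*$, the vectors $r$ and $\bar r$ are linearly independent.

We measure the size and the first moment of the tail by
\begin{align*}
I(s)&=\sup_\theta\ s^{-\frac{d+1}2}\int\rme^{|z|/(2\sqrt s)}\,\rme^{\eta z\cdot\theta}\,|u(s,X(s)\theta+z)|\rmd z,\\
\mathsf a(s,\theta)&=\frac{\iota H(1,0)}{D}\,s^{-\frac{d+2}2}\rme^{-\rmi\vartheta(s)}\int(z\cdot\theta)\,\rme^{-\nu_*z\cdot\theta}\,\rad\,u(s,X(s)\theta+z)\rmd z .
\end{align*}
For fixed large $s$, both $I(s)$ and $\mathsf a(s)=\mathsf a(s,\cdot)\in C(\Sp)$ depend continuously on $u(s)\in Y$. Moreover $\|\mathsf a(s)\|\leq CI(s)$.

\paragraph{Geometry.}
By isotropy, it is enough to prove all estimates for $\theta=e_1$. For $x=X(\sigma)e_1+z$ with $z=(\xi,y)$, let $\xr=|x|-X(\sigma)$ and $h=|x|-x_1\geq0$. Then
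\begin{equation}\label{e:geo}
\xi=\xr-h,\qquad|z|^2=\xr^2+2X(\sigma)h,\qquad\rme^{\eta\xi}u(\sigma,x)=\rme^{-\eta h}v(\sigma,\xr,x/|x|).
\end{equation}
In particular $|z|/\sqrt\sigma\leq|\xr|/\sqrt\sigma+\sqrt{2ch}$, so that for every $R$
\begin{equation}\label{e:geo2}
\rme^{-\eta h/4}\,\rme^{-R|\xr|/\sqrt\sigma}\leq C_R\,\rme^{-R|z|/\sqrt\sigma}.
\end{equation}
For $\xi\leq0$, \eqref{e:env} gives $|v|\leq C_0\rme^{\eta\xi}$. Together with \eqref{e:geo} and \eqref{e:geo2}, this shows that
\begin{equation}\label{e:vI}
|v(t,\xi,\theta)|\leq C_1\sqrt t\,\rme^{-\xi/\sqrt t}\ \text{ for all }\xi\geq0,\ \theta\in\Sp\qquad\Longrightarrow\qquad I(t)\leq C(1+C_1).
\end{equation}

\paragraph{The nonlinearity hardly changes the slope of the tail.}
Given $s<t$, set
\[
Z_\sigma=\frac{d+2}{2\eta}\log\frac t\sigma,\qquad\Theta=\rme^{\eta Z_s}=(t/s)^{\frac{d+2}2},\qquad F(z)=\rme^{\eta\xi}u(s,X(s)e_1+z).
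\]
Note that
\begin{equation}\label{e:phase}
X(t)-c(t-\sigma)=X(\sigma)-Z_\sigma,\qquad\vartheta(t)=\vartheta(s)+\omega_*(t-s)-k_*Z_s .
\end{equation}

\begin{lemma}\label{l:source}
For $s+1\leq t\leq\min\{s^4,t_*\}$ and $\xi\geq0$,
\[
v(t,\xi,e_1)=\Theta\int K^\sharp(t-s,\xi,z')F(z'-Z_se_1)\rmd z'+\rmO\big((1+\xi s^{-1/3})\rme^{-2\xi/\sqrt t}\big).
\]
\end{lemma}

\begin{proof}
The function $V(\sigma,z)=\rme^{\eta\xi}u(\sigma,(X(\sigma)-Z_\sigma)e_1+z)$ solves $V_\sigma=\cA V+g$ with $g=\rme^{\eta\xi}\cN(u)$. We apply \eqref{e:refl}. The left side is $v(t,\xi,e_1)$, the mirror value is at most $C_0\rme^{-\eta\xi}$, and $V(s,z')=\Theta F(z'-Z_se_1)$. It remains to estimate the source.

In the notation of \eqref{e:geo}, \eqref{e:env} gives $\rme^{\eta\xi}|\cN(u)|\leq C\rme^{-\eta h-\eta|\xr|/2}$. Using \eqref{e:geo2} and shifting by $Z_\sigma$, we obtain
\[
|g(\sigma,z')|\leq C(t/\sigma)^{\frac{d+2}2}\,\rme^{-\eta|\xi'-Z_\sigma|/4}\,\rme^{-|y'|/\sqrt\sigma}.
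\]
For $\sigma\geq t/2$ this is $\rmO(\rme^{-\eta|\xi'|/4})$. Let $\tau=t-\sigma$, and fix $\tau_0\geq1$ with $4/\sqrt{\tau_0}\leq\eta/8$. The times $\tau\leq\tau_0$ contribute $\rmO(\rme^{-\eta\xi/4})$ by \eqref{e:short}. For $\tau_0\leq\tau\leq t/2$, \eqref{e:k1} gives $\int|K^\sharp||g|\rmd z'\leq C\langle\xi\rangle\tau^{-3/2}\rme^{-4\xi/\sqrt\tau}$, and we use \eqref{e:elem}. For $s\leq\sigma\leq t/2$, \eqref{e:k1} and $Z_\sigma\leq C\log t$ give
\[
\int|K^\sharp||g|\rmd z'\leq C\langle\xi\rangle\rme^{-4\xi/\sqrt t}\;t^{-\frac{d+2}2}(t/\sigma)^{\frac{d+2}2}\sigma^{\frac{d-1}2}\log t=C\langle\xi\rangle\rme^{-4\xi/\sqrt t}\sigma^{-3/2}\log t .
\]
Finally, $\int_s^\infty\sigma^{-3/2}\log t\rmd\sigma\leq Cs^{-1/3}$ because $t\leq s^4$.
\end{proof}

\begin{proposition}[The amplitude is almost conserved]\label{p:cons}
For $s^2\leq t\leq t_*$, $\xi\geq0$ and $\theta\in\Sp$,
\begin{equation}\label{e:cons}
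|v(t,\xi,\theta)-\cG_{\mathsf a(s,\theta)}(t,\xi)|\leq C(1+I(s))(1+\xi s^{-1/3})\,\rme^{-2\xi/\sqrt t},
\end{equation}
and $I(t)\leq C(1+I(s))$.
\end{proposition}

\begin{proof}
\emph{Step 1: Proof of \eqref{e:cons} for $t\leq s^4$.} Let $\tau=t-s$. We have
\[
H^\sharp=\frac{H(\tau,\xi e_1)H(\tau,z')}{H(\tau,0)}\,2\sinh\frac{\xi\xi'}{2D\tau}=\xi\xi'\,\tau^{-\frac{d+2}2}\,\Phi\Big(\frac\xi{\sqrt\tau},\frac{z'}{\sqrt\tau}\Big).
\]
The function $\Phi$ is smooth, $|\Phi|+|\nabla\Phi|\leq C\rme^{-4\xi+4|z'|}$ for $\xi\geq0$, and $\Phi(\xi,0)=D^{-1}H(1,0)\rme^{-\xi^2/(4D)}$. We replace $z'/\sqrt\tau$ by $0$ and $\tau$ by $t$. This changes $H^\sharp$ by at most
\[
C\xi|\xi'|\,t^{-\frac{d+2}2}\Big(\frac{|z'|}{\sqrt t}+\frac st\Big)\rme^{-2\xi/\sqrt t}\,\rme^{4|z'|/\sqrt\tau}.
\]
Since $s\leq\sqrt t$, this and the bound \eqref{e:k2} on $E$ give
\[
t^{\frac{d+2}2}K^\sharp=\xi\xi'\Re\Big(\frac{\iota H(1,0)}D\rme^{\rmi(k_*(\xi-\xi')+\omega_*\tau)}\rme^{-\xi^2/(4Dt)}r\rad\Big)+\rmO\Big((\xi+\sqrt s)\,\rme^{-2\xi/\sqrt t}\rme^{|z'|/(2\sqrt s)}\Big).
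\]
Insert this into Lemma~\ref{l:source}. The remainder contributes $\rmO(I(s)(1+\xi s^{-1/2})\rme^{-2\xi/\sqrt t})$. In the main term, write the factor $\xi'$ as $(\xi'-Z_s)+Z_s$. By \eqref{e:phase}, the first summand gives exactly $\cG_{\mathsf a(s,e_1)}(t,\xi)$. The second gives $\rmO(I(s)\,\xi s^{-1/2}\log s\;\rme^{-2\xi/\sqrt t})$.

\emph{Step 2: Iteration.} Let $s_n=s^{2^n}$, $a_n=\mathsf a(s_n)$ and $J_n=1+I(s_n)$. All times below are at most $t_*$. Step~1, started at $s_n$, and \eqref{e:vI} give
\begin{equation}\label{e:It}
I(t)\leq C\big(1+\|a_n\|+J_ns_n^{-1/3}\big),\qquad s_{n+1}\leq t\leq s_{n+2}.
\end{equation}
Since $\|a_n\|\leq CJ_n$, it follows that $J_n\leq C_2^nJ_0$ for some constant $C_2\geq1$. At $t=s_{n+2}$, Step~1 applies with both starting times $s_n$ and $s_{n+1}$. Subtracting the two estimates and using \eqref{e:nondeg}, we find
\[
\|a_{n+1}-a_n\|\leq CC_2^nJ_0\,s_n^{-1/3}.
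\]
For large $s$ we have $\sum_nC_2^ns_n^{-1/3}\leq2s^{-1/3}$. Hence $\|a_n-\mathsf a(s)\|\leq CJ_0s^{-1/3}$ whenever $s_{n+1}\leq t_*$. Now \eqref{e:It} improves to $I(t)\leq CJ_0$, and so $J_n\leq CJ_0$, with $C$ independent of $n$. A final application of Step~1 on $[s_{n+1},s_{n+2}]$ gives \eqref{e:cons}.
\end{proof}

\begin{corollary}\label{c:limit}
If $t_*=\infty$, then $I(t)$ is bounded for large $t$, and $\mathsf a(t)$ converges uniformly to a continuous function $a_\infty$ with $\|a_\infty-\mathsf a(s)\|\leq C(1+I(s))s^{-1/3}$. For $t\geq s^4$ and $\xi\geq0$,
\[
|v(t,\xi,\theta)-\cG_{a_\infty(\theta)}(t,\xi)|\leq C(1+I(s))(1+\xi t^{-1/6}).
\]
\end{corollary}

\begin{proof}
Apply \eqref{e:cons} with two starting times $s'<s''$ in $\{s\}\cup[s^2,\infty)$. By \eqref{e:nondeg}, $\|\mathsf a(s'')-\mathsf a(s')\|\leq C(1+I(s))(s')^{-1/3}$. For the last claim, start at $\sqrt t$.
\end{proof}

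\paragraph{Data with a Gaussian tail.}
Proposition~\ref{p:cons} says nothing before time $s^2$. We bridge this interval for the data used to prove Theorem~\ref{t:main}(i). Constants may now also depend on $a_0$.

\begin{proposition}\label{p:init}
Let $a_0:\Sp\to\Am$ be Lipschitz. Assume \eqref{e:env} with $s=T$, and
\begin{equation}\label{e:data}
|v(T,\xi,\theta)-\cG_{a_0(\theta)}(T,\xi)|\leq C_0\rme^{-\xi/\sqrt T},\qquad\xi\geq0 .
\end{equation}
Then $I(T)\leq C$, and for $T+1\leq t\leq t_*$ and $\xi\geq0$,
\begin{equation}\label{e:init}
|v(t,\xi,\theta)-\cG_{a_0(\theta)}(t,\xi)|\leq C\big(1+\xi\min\{T,t-T\}^{-1/3}\big).
\end{equation}
If $t_*\geq T^2$, then also $\|\mathsf a(T)-a_0\|\leq CT^{-1/3}$.
\end{proposition}

\begin{proof}
The bound on $I(T)$ follows from \eqref{e:vI}. It suffices to prove \eqref{e:init} for $t\leq T^2$. Indeed, comparison with \eqref{e:cons} at $t=T^2$ then gives the bound on $\mathsf a(T)-a_0$, by \eqref{e:nondeg}, and \eqref{e:cons} covers all later times.

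Let $\Gamma(z)=H(T,z)/H(T,0)$ and $\xi_+=\max\{\xi,0\}$. We first show that
\begin{equation}\label{e:F}
F(z)=\xi_+\Re\big(a_0(e_1)\rme^{\rmi(k_*\xi+\vartheta(T))}\Gamma(z)r\big)+\rmO\big(\rme^{-|z|/\sqrt T}\big).
\end{equation}
By \eqref{e:geo}, \eqref{e:geo2} and \eqref{e:data}, up to an error of this size $F(z)$ equals
\[
(\xr)_+\Re\big(a_0(x/|x|)\,\rme^{\rmi(k_*\xi+\vartheta(T))}\,\rme^{\nu_*h-\xr^2/(4DT)}r\big).
\]
For $|z|\geq T^{3/5}$, this expression and the main term of \eqref{e:F} are both $\rmO(\sqrt T\rme^{-2|z|/\sqrt T})$, which suffices. For $|z|\leq T^{3/5}$ we have
\[
\xr=\xi+h,\qquad\frac x{|x|}=e_1+\rmO\Big(\frac{|y|}T\Big),\qquad\nu_*h=\frac{\nu_*|y|^2}{|x|+x_1}=-\frac{|y|^2}{4D_\perp T}+\rmO\big(T^{-1/2}\langle z/\sqrt T\rangle^3\big).
\]
Each of the three corresponding replacements costs at most a polynomial in $|z|/\sqrt T$ times a Gaussian in $|z|/\sqrt T$. This proves \eqref{e:F}. Since $Z_T\leq C\log T$, it follows that
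\begin{equation}\label{e:F2}
F(z'-Z_Te_1)=\xi'_+\Re\big(\tilde a\,\rme^{\rmi k_*\xi'}\Gamma(z')r\big)+\rmO\big((1+Z_T)\rme^{-|z'|/\sqrt T}\big),
\end{equation}
where $\tilde a=a_0(e_1)\rme^{\rmi(\vartheta(T)-k_*Z_T)}$.

Next, with $\tau=t-T$,
\begin{align}
\Theta(1+Z_T)\int\big(|K^\sharp|+|H^\sharp|\big)\rme^{-|z'|/\sqrt T}\rmd z'&\leq C(1+\xi T^{-1/3}),\label{e:i1}\\
\Theta\int\big(|E|+|\partial_{\xi'}H^\sharp|\big)|\xi'|\,\rme^{-|z'|/\sqrt T}\rmd z'&\leq C\big(1+\xi\min\{T,\tau\}^{-1/2}\big).\label{e:i2}
\end{align}
For $\tau\leq T$, the quantities $\Theta$ and $Z_T$ are bounded. We then use the first entries of the minima in \eqref{e:k1} and \eqref{e:k2}, together with $\int\mathsf g\leq C$ and $\int|\xi'|\mathsf g\leq C(\xi+\sqrt\tau)$. For $\tau\geq T$ we use the second entries and $\Theta\mathsf g/\tau\leq CT^{-(d+2)/2}$.

Insert \eqref{e:F2} into Lemma~\ref{l:source}. By \eqref{e:i1} and \eqref{e:i2}, we may drop the remainder in \eqref{e:F2} and the kernel $E$. What is left is a product of two real parts. In the oscillatory case it contains a cross term with the factor $\rme^{-2\rmi k_*\xi'}H^\sharp\xi'_+\overline\Gamma\,\rad\bar r$. If $k_*=0$, this term vanishes, because $\bar r$ belongs to the eigenvalue $-\rmi\omega_*$. If $k_*\neq0$, one integration by parts in $\xi'$ reduces it to \eqref{e:i1} and \eqref{e:i2}. The remaining term is
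\[
\Re\Big(\tilde a\,\rme^{\rmi(k_*\xi+\omega_*\tau)}r\;\Theta\int H^\sharp(\tau,\xi,z')\,\xi'_+\Gamma(z')\rmd z'\Big).
\]
By odd reflection, the integral is the convolution of $H(\tau)$ with $\xi\Gamma=-2DT\,\partial_\xi H(T)/H(T,0)$, evaluated at $\xi e_1$. It therefore equals $\Theta^{-1}\xi\rme^{-\xi^2/(4Dt)}$. By \eqref{e:phase}, the remaining term is $\cG_{a_0(e_1)}(t,\xi)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}, part IV --- selection}\label{s:sel}

Let $\Am_0=\{b\in\Am:A^{-1}\leq|b|\leq A\}$, with $A$ so large that the amplitude under consideration ($a_0$ in part (i), $a[u_0]$ in part (ii)) takes values in the interior of $\Am_0$. Let $\delta$ be given by Proposition~\ref{p:liou}.

We record three simple facts. First, $b\mapsto\rho_\beta q_b(0,\cdot)$ is continuous in the supremum norm, since $q$ is uniformly continuous and $\beta<\eta$. Second, as a consequence, $\dist_a(u,t)$ is continuous in $t$ for solutions in $Y$, and continuous in $a$ uniformly in $t$. Third, as long as $\dist_a(u,t)\leq\delta$ with $a$ taking values in $\Am_0$, the bound \eqref{e:env} holds with a fixed $C_0$, and the solution cannot blow up.

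\begin{lemma}\label{l:comp}
Let $a:\Sp\to\Am_0$ be continuous, and let $t_j,\tau_j\to\infty$ and $\eps_j\to0$. Suppose that the solutions $u_j$ satisfy, for $t_j-\tau_j\leq t\leq t_j$, $\xi\geq0$ and $\theta\in\Sp$,
\[
\dist_a(u_j,t)\leq\delta,\qquad|v_j(t,\xi,\theta)-\cG_{a(\theta)}(t,\xi)|\leq C+\eps_j\xi .
\]
Then $\dist_a(u_j,t_j)\to0$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, the weighted difference in the definition of $\dist_a(u_j,t_j)$ stays away from zero at points $x_j=(X(t_j)+\xi_j)\theta_j$. For $\xi\geq0$ this difference is $\rmO(\langle\xi\rangle\rme^{-\eta\xi/4})$, so $\xi_j$ is bounded above. We may assume that $a(\theta_j)\rme^{\rmi\vartheta(t_j)}\to b\in\Am_0$, and for each $j$ we choose coordinates in which $\theta_j=e_1$.

Suppose that $\xi_j$ is bounded. The functions
\[
U_j(t,z)=u_j(t_j+t,x),\qquad x=(X(t_j)+ct)e_1+z,
\]
are uniformly bounded, so a subsequence converges locally uniformly to an ancient solution $U$ of \eqref{e:co}. On bounded sets of $(t,z)$ we have
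\[
|x|-X(t_j+t)\to\xi,\qquad x/|x|\to e_1,\qquad\vartheta(t_j+t)-\vartheta(t_j)\to\omega_*t .
\]
Hence the comparison profile in $\dist_a$ converges to $q_b(t,\xi)$, and the two assumptions become
\[
\|\rho_\beta(U-q_b)\|\leq\delta,\qquad\big|\rme^{\eta\xi}U-\xi\Re\big(b\,\rme^{\rmi(k_*\xi+\omega_*t)}r\big)\big|\leq C\quad\text{for }\xi\geq0 .
\]
By Hypothesis~\ref{h:2}, $\rho_\eta(U-q_b)$ is bounded. Proposition~\ref{p:liou} gives $U=q_b$, which contradicts the choice of $x_j$.

Suppose that $\xi_j\to-\infty$. Since $u_j$ and $q$ are bounded, this is possible only if $\kappa=0$. A subsequence of $U_j(t,z)=u_j(t_j+t,x_j+cte_1+z)$ then converges to an ancient solution with $0<\|U-u_-\|\leq\delta$. This again contradicts Proposition~\ref{p:liou}.
\end{proof}

\paragraph{Proof of (i).}
By approximation we may assume that $a_0$ is Lipschitz. For large $T$, with $\xi=|x|-X(T)$ and $\theta=x/|x|$, define
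\[
\tilde u_T(x)=|G|\,q_b(0,\xi),\qquad G=\rme^{-\xi_+^2/(4DT)},\qquad b=a_0(\theta)\,\rme^{\rmi\vartheta(T)}\,G/|G| .
\]
We make $\tilde u_T$ continuous at the origin by interpolating linearly along rays in $|x|\leq1$, towards $u_-$ in case (a) and towards $0$ in case (b). We also cut it off at a very large radius. This gives compactly supported continuous functions $u_T$, with values in $\cU$, such that $\sup\rho_{2\eta}(\xi)|u_T-\tilde u_T|\to0$ as $T\to\infty$. Let $u$ be the solution with $u(T)=u_T$. By Hypothesis~\ref{h:2}, \eqref{e:data} holds with $C_0$ independent of $T$, and $\dist_{a_0}(u,T)\to0$ as $T\to\infty$.

\emph{Trapping.} We claim that, for large $T$, $\dist_{a_0}(u,t)<\delta/2$ for all $t\geq T$. Otherwise there are $T_j\to\infty$, with solutions $u_j$, and first times $t_j>T_j$ at which the distance equals $\delta/2$. If $t_j-T_j\to\infty$ along a subsequence, Proposition~\ref{p:init} shows that Lemma~\ref{l:comp} applies with $\tau_j=(t_j-T_j)/2$. This is a contradiction.

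If $t_j-T_j$ is bounded, we repeat the proof of Lemma~\ref{l:comp} with continuous dependence in place of the Liouville theorem. By \eqref{e:gron}, $|u_j(t_j,x)|\leq C\rme^{-\frac78\eta(|x|-X(t_j))}$, so $\xi_j$ is again bounded above. At the time $t=T_j-t_j$, the difference $U_j-q_b$, respectively $U_j-u_-$, is bounded and tends to zero locally uniformly. By \eqref{e:gron} with $\rho=\rme^{-|z|}$, the same holds at $t=0$. This contradicts the choice of $x_j$.

\emph{Convergence.} Fix a large $T$. Corollary~\ref{c:limit} and Proposition~\ref{p:init} give a continuous $a_\infty$ with $\|a_\infty-a_0\|\leq CT^{-1/3}<\eps$. For large $T$, it takes values in $\Am_0$, and $\dist_{a_\infty}(u,t)\leq\delta$ for all $t\geq T$. By Corollary~\ref{c:limit}, Lemma~\ref{l:comp} applies to $u_j=u$, $a=a_\infty$ and any sequence $t_j\to\infty$. Hence $\dist_{a_\infty}(u,t)\to0$.

Finally, we move the initial time from $T$ to $0$. Since $X(t+T)=X(t)+cT+\rmo(1)$ and $\vartheta(t+T)=\vartheta(t)+\omega_*T+\rmo(1)$, we obtain $u_T\in\cB$ with $a[u_T]=\alpha a_\infty$, where $\alpha=\rme^{(\rmi\omega_*-c\nu_*)T}$. \qed

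\paragraph{Proof of (ii).}
Let $u_0\in\cB$, with solution $u$ and amplitude $a=a[u_0]$. Then \eqref{e:env} holds for all large times, and Corollary~\ref{c:limit} applies. We have $a_\infty=a$. Indeed, let $t\to\infty$ along a sequence with $\rme^{\rmi\vartheta(t)}\to\zeta$, at fixed $\xi$ and $\theta$. Comparing the two descriptions of $v$ shows that $\xi\Re\big((a_\infty(\theta)-a(\theta))\zeta\rme^{\rmi k_*\xi}r\big)$ is bounded in $\xi\geq0$. This forces $a_\infty(\theta)=a(\theta)$, as in \eqref{e:nondeg}. In particular, $a[u_0]$ is uniquely defined.

Now let $u_0^j\to u_0$ in $Y$. For large $j$ these data take values in $\cU$. By continuous dependence on compact time intervals, we can choose $s_j\to\infty$ so slowly that the solutions $u_j$ exist up to time $2s_j^2$ and satisfy
\[
\sup_{s_j\leq t\leq2s_j^2}\dist_a(u_j,t)\to0,\qquad I_j(s_j)\leq C,\qquad\|\mathsf a_j(s_j)-a\|\to0 .
\]
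Suppose that, for infinitely many $j$, there is a first time $t_j>2s_j^2$ with $\dist_a(u_j,t_j)=\delta/2$. By Proposition~\ref{p:cons} with $s=s_j$, Lemma~\ref{l:comp} applies with $\tau_j=s_j^2$. This is a contradiction. So for large $j$ the solution $u_j$ is global, and $\dist_a(u_j,t)<\delta/2$ for $t\geq s_j$.

Corollary~\ref{c:limit} gives limiting amplitudes $a^j_\infty$ with $\|a^j_\infty-a\|\to0$. The convergence argument in the proof of (i) shows that $u_0^j\in\cB$ and $a[u_0^j]=a^j_\infty$ for large $j$. This proves (ii).

The statement on winding numbers follows from (i) and (ii), since the winding number is unchanged by small perturbations and by constant factors. \qed

\section{Proof of Propositions \ref{p:equal} and \ref{p:staged} --- multiple fronts and staged invasion}

\paragraph{Equal diffusivities.}
Only Hypothesis~\ref{h:3} depends on $d$. For $u_t=\Delta u+f(u)$, a mode with parameters $(\lambda,\ell)$ gives a mode with parameters $(\lambda+|\ell|^2,0)$ and the same $\varphi$. This proves the first claim.

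In the scalar case, Hypothesis~\ref{h:1} and the stability of $u_-$ are immediate. Suppose that $\varphi$ is the profile of a mode of $q$ with $\ell=0$, $\Re\lambda\geq0$ and $\rho_\eta\varphi$ bounded. Then $\psi=\rme^{\eta\xi}\varphi$ is bounded, decays at $-\infty$, and solves
\[
\psi''+(f'(q)-\eta^2)\psi=\lambda\psi .
\]
For $\lambda=0$ this equation has the positive solution $\psi_0=-\rme^{\eta\xi}q'$, so the self-adjoint operator on the left is nonpositive. If $\lambda\neq0$, then $\psi$ also decays exponentially at $+\infty$ and is an eigenfunction, which is impossible. If $\lambda=0$, the Wronskian of $\psi$ and $\psi_0$ vanishes at $-\infty$. Then $\psi$ is a multiple of the unbounded function $\psi_0$, which is impossible as well. \qed

\paragraph{Staged invasion.}
Hypotheses~\ref{h:1} and \ref{h:2} hold with $c=2$ and $\eta=1$, since $M(\nu)=\mathrm{diag}\big((\nu+1)^2,(\nu+1)^2-2+\mu\big)$. The rectangle $\cK$ is invariant by the maximum principle, applied to each equation.

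Let $w=(w_1,0)$ be the front or its wake. For a mode of $w$, the components of $\psi=\rme^\xi\varphi$ solve
\[
\psi_i''=(\lambda+|\ell|^2+Q_i)\psi_i,\qquad Q_1=3w_1^2>0,\qquad Q_2=2-2w_1^2-\mu>0 .
\]
If $\Re\lambda\geq0$, then $(|\psi_i|^2)''\geq2Q_i|\psi_i|^2$, so a bounded $\psi_i$ vanishes. This is Hypothesis~\ref{h:3}.

Let $\gamma=0$, and let $U$ be as in Hypothesis~\ref{h:4}(b). The bounded function $V=\rme^\xi(U_1-1)$ is an ancient solution of $V_t=\Delta V-(1+U_1+U_1^2)V$. Since $1+U_1+U_1^2\geq3/4$, the maximum principle gives $U_1=1$. Then $V=\rme^\xi U_2$ solves $V_t=\Delta V+\big((1+\mu)(1-U_2^2)-1\big)V$. The coefficient is at most $\mu<0$, so $U_2=0$.

Now let $\gamma$ be large. Apply Theorem~\ref{t:main}(i) to the first equation alone, with $\kappa=0$. Its proof gives a datum $u_1^0$ with values in $[0,1]$ such that $(u_1^0,0)\in\cB$ and $u_1\to1$ locally uniformly. Take any nonzero $u_2^0\in Y$ with $0\leq u_2^0<1$. On every ball, $2u_1^2-1+\mu\geq(1+\mu)/2>0$ for large times. Comparison with the Fisher--KPP Dirichlet problem on large balls shows that $u_2\to1$ locally uniformly. Moreover,
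\[
\partial_tu_2\geq\Delta u_2+\gamma\,u_2(1-u_2^2)(u_2^2-2/\gamma).
\]
For large $\gamma$ this nonlinearity is bistable on $[0,1]$, and its front speed is at least a constant times $\sqrt\gamma$, hence larger than $2$. Data close to $1$ on a large ball spread with that speed \cite{AW}. So $u_2\to1$ on the sphere $|x|=X(t)$, and $(u_1^0,u_2^0)\notin\cB$, however small $u_2^0$ is. \qed

\section{Proof of Proposition \ref{p:sh} --- the Swift--Hohenberg equation}

We rely on the monotonicity of the cubic term and on weighted energy estimates, which were used for \eqref{e:sh} in \cite{CE2}. We write $\|\cdot\|_2$ for the $L^2$ norm in space.

\paragraph{The linear operator.}
With the constants \eqref{e:shc}, a direct computation gives
\[
A(k)=-(|k|^2-k_*^2)^2-4\eta^2|k'|^2+4\rmi\eta k_1(3k_*^2-|k|^2).
\]
Thus $A(\pm k_*e_1)=\pm\rmi\omega_*$ and $\nabla A(\pm k_*e_1)=0$, and Hypothesis~\ref{h:1} holds with $\Re D=4k_*^2$. For real $f$, let
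\[
\cD(f)=-\int f\cA f=\|(\Delta+k_*^2)f\|_2^2+4\eta^2\|\nabla_yf\|_2^2 .
\]
Suppose that $|\nabla\Psi|\leq\eps$ and $|\partial^\alpha\Psi|\leq\eps^2$ for $2\leq|\alpha|\leq4$, with $\eps$ small. Then
\begin{equation}\label{e:energy}
\int f\,\rme^{-\Psi}\cA(\rme^\Psi f)\leq-\tfrac12\cD(f)+C\eps^2\|f\|_2^2 .
\end{equation}
Indeed, $\rme^{-\Psi}\cA\rme^\Psi=\cA+\sum_j(\partial_j\Psi)\cA_j+\mathcal R$, where $\cA_j$ has the symbol $-\rmi\partial_{k_j}A$, and $\mathcal R$ has order two and coefficients of size $\rmO(\eps^2)$. Since $|\nabla A(k)|^2\leq C\langle k\rangle^2|\Re A(k)|$, we have $\|\cA_jf\|_{H^{-1}}^2\leq C\cD(f)$. Also $\|f\|_{H^2}^2\leq C(\cD(f)+\|f\|_2^2)$. Young's inequality gives \eqref{e:energy}.

\paragraph{Boundedness.}
For $\psi=\rme^{-\langle x-x_0\rangle}$, a solution of \eqref{e:sh} satisfies
\[
\frac{\mathrm d}{\mathrm dt}\int\psi^2u^2\leq\int\psi^2(Cu^2-2u^4)\leq C-\int\psi^2u^2 .
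\]
So the $L^2$ norms of $u$ on unit balls are bounded in terms of $\|u(0)\|$, and the $L^1$ norms of $u^3$ on unit balls are at most $C\|u(t)\|$. By \eqref{e:short}, for $0<\tau\leq\min\{1,t\}$,
\[
\|u(t)\|\leq C_\tau+C\tau^{1-d/4}\sup_{t-\tau\leq\sigma\leq t}\|u(\sigma)\| .
\]
For $d\leq3$ we choose $\tau$ small and obtain a bound on $\|u(t)\|$ in terms of $\|u(0)\|$. Any bounded open interval can therefore serve as $\cU$, once it contains the closure of the range of $sq$, $0\leq s\leq1$. The same argument applies with an additional bounded forcing and bounded linear damping.

\paragraph{A Liouville theorem for absorbing potentials.}

\begin{lemma}\label{l:absorb}
Let $V$ be a bounded real ancient solution of $V_t=\cA V-QV$, with $Q\geq0$ bounded. If $|V|\leq C\rme^{b\xi}$ and $Q\leq C\rme^{-b\xi}$ for some $b>0$, then $V=0$.
\end{lemma}

\begin{proof}
For a function $f(t,y)$, let $[f]_R^2$ be the supremum of the averages of $f^2$ over the boxes $(t_0-R^2,t_0)\times(y_0+[-R,R]^{d-1})$ with $t_0\leq0$. Set
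\[
m_R=\sup_\xi\,[V(\cdot,\xi,\cdot)]_R,\qquad G(t,y)^2=\int_{|\xi|\leq R}QV^2\rmd\xi .
\]
Apply \eqref{e:energy} with $\Psi=\langle(\xi,y-y_0)/R\rangle$ and $f=\rme^{-\Psi}V$. This gives
\[
\frac{\mathrm d}{\mathrm dt}\|f\|_2^2+2\int Qf^2\leq CR^{-2}\|f\|_2^2 .
\]
Multiply by a cutoff that increases linearly from $0$ to $1$ on $[t_0-2R^2,t_0-R^2]$, and integrate:
\[
\int_{t_0-R^2}^{t_0}\int Qf^2\leq CR^{-2}\int_{t_0-2R^2}^{t_0}\|f\|_2^2\leq CR^dm_R^2 .
\]
Boxes have volume of order $R^{d+1}$, so $[G]_R\leq CR^{-1/2}m_R$.

Now let $\Lambda=R^{1/4}$, and use the representation in Lemma~\ref{l:max} with $g=-QV$ and with the mirror moved to $\xi=-\Lambda$. The values of $V$ in $\xi\leq-\Lambda$, and the source in $|\xi'|\geq\Lambda$, contribute $\rmO(\rme^{-b\Lambda/2})$. The remaining source satisfies $\int_{|\xi'|\leq\Lambda}|g|\rmd\xi'\leq C\Lambda^{1/2}G$. By \eqref{e:k3} and Minkowski's inequality,
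\[
m_R\leq C\rme^{-b\Lambda/2}+C\Lambda^{3/2}[G]_R\leq C\rme^{-b\Lambda/2}+CR^{-1/8}m_R .
\]
Hence $R^{d+1}m_R^2\to0$ as $R\to\infty$, and $V=0$.
\end{proof}

\paragraph{Existence of the front.}
Here we work with $d=1$. Let $q^0=\chi(\xi)\,\xi\rme^{-\eta\xi}\cos(k_*\xi+\omega_*t)$, with $\chi$ as in \S\ref{s:liou}. Because $\nu_*$ is a double root, $q^0_t=\cL_0q^0$ for $\xi>0$. For $0<\eps\leq1$, solve
\[
U_t=\cL_0U-U^3-\eps(U-q^0),\qquad U(0)=q^0(0).
\]
The solution is bounded, uniformly in $t$ and $\eps$. The function $V=\rme^{\eta\xi}(U-q^0)$ lies in $L^2$ and solves
\begin{equation}\label{e:damped}
V_t=\cA V-(\eps+Q)V+g_0,\qquad Q=U^2+Uq^0+(q^0)^2\geq0 .
\end{equation}
Here $g_0=\rme^{\eta\xi}\big(\cL_0q^0-q^0_t-(q^0)^3\big)$ vanishes for $\xi\leq-1$, and $|g_0|\leq C\langle\xi\rangle^3\rme^{-2\eta\xi}$.

The difference $V(t+p)-V(t)$ solves an equation of the form \eqref{e:damped} with a nonnegative potential and no source. It thus decays like $\rme^{-\eps t}$ in $L^2$, and $U(t+jp)$ converges as $j\to\infty$ to a $p$-periodic solution $U_\eps$. For this solution, $|V_\eps|\leq C\rme^{\eta\xi}$ gives
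\[
\int_0^p\cD(V_\eps)\rmd t\leq\int_0^p\!\!\int g_0V_\eps\leq C .
\]
Letting $\eps\to0$ along a sequence, we obtain a bounded $p$-periodic solution $q$ of \eqref{e:co} for which $V=\rme^{\eta\xi}(q-q^0)$ satisfies $V_{\xi\xi}+k_*^2V\in L^2((0,p)\times\R)$.

Variation of constants in $\xi$ gives $\|V(\cdot,\xi)\|_{L^2(0,p)}\leq C\langle\xi\rangle^{1/2}$. The potential and the source in \eqref{e:damped} are bounded, so \eqref{e:short} implies
\[
|V(t,\xi)|\leq C+C\int\rme^{-|\xi-\xi'|}|V(t',\xi')|\rmd\xi'\qquad\text{for }t-2p\leq t'\leq t-p .
\]
Averaging over $t'$, we get $|V|\leq C\langle\xi\rangle^{1/2}$. Then $g_0-QV$ is exponentially localized, and $V$ is bounded by Lemma~\ref{l:max}. This is Hypothesis~\ref{h:2}, with $r=1$.

The solution $-q(t+p/2,\xi)$ has the same asymptotics as $q$. Lemma~\ref{l:absorb}, applied to $\rme^{\eta\xi}$ times their difference, shows that $q(t+p/2,\xi)=-q(t,\xi)$.

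\paragraph{The wakes.}
As for other gradient flows \cite{Sc}, the averaged energy flux is monotone in $\xi$. Put $\dot q=q_t-cq_\xi$, $\phi=q+q_{\xi\xi}$, and
\[
\mathcal H(\xi)=\int_0^p\Big[c\big(\tfrac12\phi^2-\tfrac\mu2q^2+\tfrac14q^4\big)+\phi\,\dot q_\xi-\phi_\xi\,\dot q\Big]\rmd t .
\]
The equation gives $\mathcal H'(\xi)=\int_0^p\dot q^2\rmd t$. All derivatives of $q$ are bounded and decay at $+\infty$, so $\mathcal H$ is bounded and $\mathcal H(+\infty)=0$. Moreover $\dot q\not\equiv0$, since otherwise $q$ would be periodic in $\xi$. Hence $\mathcal H(-\infty)<0$.

On every wake, $\mathcal H$ equals this negative constant. So every wake is nonzero and has the form $w_0(\xi+ct)$, where $w_0$ is a stationary solution of \eqref{e:sh}. With $k_0=\omega_*/c$, we also have $w_0(x+\pi/k_0)=-w_0(x)$.

Suppose that the minimal period of $w_0$ is smaller than $2\pi/k_0$. By this symmetry, all Fourier modes of $w_0$ then have wavenumbers $|k|\geq3k_0$. Since $k_0\geq\frac34k_*$, they satisfy $(k^2-1)^2\geq(4+15\eta^2)^2>\mu$. Testing the stationary equation with $w_0$ gives $w_0=0$, a contradiction.

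\paragraph{Hypotheses \ref{h:3} and \ref{h:4}.}
Let $0<\kappa<\eta$. Suppose that $W$ is a mode of $q$ with $\Re\lambda\geq0$ and $\rho_\eta\varphi$ bounded. Then Lemma~\ref{l:absorb} applies to the real and imaginary parts of $\rme^{\eta\xi}W$, with $Q=3q^2$ and $b=\eta-\kappa$. So there is no such mode.

Next we claim that there is $c_1>0$ such that, for all wakes $w$ and all times,
\begin{equation}\label{e:coerc}
\tfrac12\cD(f)+\tfrac34\int w^2f^2\geq c_1\|f\|_2^2 .
\end{equation}
The profiles $w_0$ form a compact set of nonzero $cp$-periodic functions, and a solution of $f''+k_*^2f=0$ that vanishes on an interval is zero. By compactness, therefore,
\[
\int_Jf^2\rmd\xi\leq C\int_J\big((f_{\xi\xi}+k_*^2f)^2+w_0^2f^2\big)\rmd\xi
\]
on all intervals $J$ of length $cp$, with a uniform constant. Sum over such intervals, integrate in $y$, and use $(k_1^2-k_*^2)^2\leq C|\Re A(k)|$. This gives \eqref{e:coerc}.

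Finally, let $W$ be the real or imaginary part of a mode of a wake $w$ with $\Re\lambda\geq0$, or let $W=U-w$ for a bounded ancient solution $U$. Assume that $\rme^{\kappa\xi}W$ is bounded for $t\leq0$. In both cases $W_t=\cL_0W-QW$ with $Q\geq\frac34w^2$. Let
\[
\Psi=(\eta-\kappa)\xi+\langle z/R\rangle,\qquad f=\rme^{-\Psi}\rme^{\eta\xi}W .
\]
If $\eta-\kappa$ and $1/R$ are small, \eqref{e:energy} and \eqref{e:coerc} give $\frac{\mathrm d}{\mathrm dt}\|f\|_2^2\leq-c_1\|f\|_2^2$. Since $\|f\|_2$ is bounded as $t\to-\infty$, we conclude that $W=0$. Thus Hypotheses~\ref{h:3} and \ref{h:4}(b) hold for $\kappa$ close to $\eta$. \qed

\section{Discussion}

We proved that marginally stable pulled fronts are selected from compactly supported data in every dimension, provided that they outrun their wake. The proof also suggests an answer to the question in \cite{AHS} of how the state in the wake is chosen. Proposition~\ref{p:cons} does not refer to any front. It shows that the leading edge passes one number per direction to the interface, namely the amplitude. Near the interface, the solution then approaches the set of ancient solutions with that amplitude. A marginally stable front that outruns its wake is an isolated point of this set, by Proposition~\ref{p:liou}, and the examples of \cite{AHS} show that there can be many such points.

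Theorem~\ref{t:main} is a local result. It does not say how large the basin is, or what its boundary looks like. For oscillatory fronts in the plane, it does show that every path of initial data from rings to spirals must leave the basin. We expect that this typically happens when the amplitude vanishes in one direction. For $\kappa>0$ the theorem makes no statement far behind the front, where the solution may contain defects or undergo secondary instabilities.

Hypothesis~\ref{h:4}(b) is a nonlinear condition and can be hard to check. Proposition~\ref{p:staged} shows that some such condition is needed for unstable wakes. For diffusively stable patterns it might be possible to replace it by a stability assumption on the core of the invaded region.

Two further questions remain open. First, Hypothesis~\ref{h:3} includes transverse wavenumbers. In the leading edge these are automatically stable, as seen in Lemma~\ref{l:gauss}, but with unequal diffusivities the interface need not be, and we do not know what is selected then. Second, we used isotropy to find a real reflection that preserves the Gaussian $H$. For oscillatory fronts in anisotropic media the effective diffusion matrix is complex, such a reflection need not exist, and the method of images would have to be modified.

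\end{document}
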